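\documentclass[12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath, amssymb, amsthm}
\usepackage[a4paper, total={6in, 9in}, centering]{geometry}
\usepackage{enumerate}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\DeclareMathOperator{\loc}{loc}
\newcommand{\R}{\mathbb{R}}
\newcommand{\so}{\mathfrak{so}}

\title[Uniqueness of ancient ovals]{Uniqueness of ancient ovals for fully nonlinear curvature flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We complete the classification of convex, uniformly two-convex ancient solutions for a large class of fully nonlinear curvature flows in $\R^{n+1}$. When $n \geq 3$ there are exactly four such solutions up to symmetries: the shrinking sphere, the shrinking cylinder, the bowl soliton and one ancient oval. When $n=2$ the same list contains all the noncollapsing solutions. The compact case proves a conjecture of Cogo, Lynch and Vi\v{c}\'{a}nek Mart\'{i}nez, who classified the noncompact solutions under a noncollapsing hypothesis.
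\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Ancient solutions model the regions of high curvature that develop under a geometric flow, and one expects very few of them to exist. For the mean curvature flow of two-convex hypersurfaces this has been confirmed. Among convex, noncollapsing, uniformly two-convex ancient solutions, Brendle and Choi \cite{BC19,BC21} showed that the only noncompact examples are the cylinder and the bowl soliton. Angenent, Daskalopoulos and Sesum \cite{ADS19,ADS20} showed that the only compact examples are the sphere and the oval of White \cite{Whi03} and Haslhofer--Hershkovits \cite{HH}. More recently Bamler and Lai \cite{BLa,BLb} classified all asymptotically cylindrical ancient mean curvature flows (see also \cite{CDZ,CH}).

Some geometric problems call for a speed which is a nonlinear function of the principal curvatures. A prominent example is the speed
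\begin{equation}\label{BH speed}
\gamma(\lambda)=\bigg(\sum_{i<j}\frac{1}{\lambda_i+\lambda_j}\bigg)^{-1}
\end{equation}
of Brendle and Huisken \cite{BH}. Such flows have no known substitute for Huisken's monotonicity formula, and their ancient solutions are much less well understood. Lynch \cite{Lyn} classified the convex ones of Type I. Cogo, Lynch and Vi\v{c}\'{a}nek Mart\'{i}nez \cite{CLV} extended the Brendle--Choi theorem to this setting, and conjectured that the oval is also unique.

In this paper we prove their conjecture for all the speeds they consider. We also show that the noncollapsing hypothesis can be dropped, in both the compact and the noncompact case, as soon as $n\geq 3$.

\subsection{Main results} Our assumptions on the speed are those of \cite{CLV}. Let $n\geq2$, and let $\Gamma\subset\R^n$ be an open convex symmetric cone containing $\R^n_+$ and $\{0\}\times\R^{n-1}_+$. The function $\gamma\in C^\infty(\Gamma)$ is positive, symmetric and one-homogeneous, its partial derivatives $\dot\gamma^i$ are positive, and it is either convex or concave. Finally, $-\gamma(\lambda_1^{-1},\dots,\lambda_n^{-1})$ and $-\gamma(0,\lambda_2^{-1},\dots,\lambda_n^{-1})$ are strictly concave functions of their positive arguments. The mean curvature is an example, and so is \eqref{BH speed} when $n\geq3$. Two constants appear throughout:
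\[a:=\dot\gamma^1(0,1,\dots,1),\qquad b:=\gamma(0,1,\dots,1).\]

A $G$-flow is a smooth family of embedded hypersurfaces $M_t\subset\R^{n+1}$ with velocity $-G\nu$. Here $\nu$ is the outward normal and $G=\gamma(\lambda_1,\dots,\lambda_n)$, where $\lambda_1\leq\dots\leq\lambda_n$ are the principal curvatures. We call the flow
\begin{enumerate}
\item \emph{convex} if each $M_t$ bounds an open convex set $\Omega_t$;
\item \emph{uniformly two-convex} if $\lambda_1+\lambda_2\geq\beta H$ for a constant $\beta>0$;
\item \emph{noncollapsing} if, for a constant $\alpha>0$, every $x\in M_t$ is touched by a ball in $\Omega_t$ of radius $\alpha/G(x,t)$.
\end{enumerate}
The \emph{bowl} is the rotationally symmetric translating $G$-flow, which is unique up to rigid motions and scaling. An \emph{oval} is a compact ancient $G$-flow with properties (1)--(3) which is not a shrinking sphere. Two flows are \emph{equivalent} if they agree on their common time interval after a rigid motion, a time translation and a parabolic rescaling.

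\begin{theorem}\label{main}
Let $M_t$, $t\in(-\infty,T]$, be a convex, uniformly two-convex ancient $G$-flow. If $n=2$, assume also that it is noncollapsing. Then $M_t$ is equivalent to one of four flows: the shrinking round $S^n$, the shrinking round $\R\times S^{n-1}$, the bowl, or the oval of Theorem~\ref{oval}.
\end{theorem}

The extra hypothesis for $n=2$ is necessary, since the product of a Grim Reaper with a line is a convex, uniformly two-convex $G$-flow in $\R^3$. Uniform two-convexity cannot be dropped either: for the mean curvature flow there are continuous families of inequivalent compact ancient solutions \cite{DH}.

Theorem~\ref{main} combines \cite[Theorem~1.1]{CLV}, which we use and do not reprove, with the next two results. The first settles \cite[Conjecture~1.4]{CLV}.

\begin{theorem}\label{oval}
Up to equivalence there is exactly one oval. It is $O(n)\times O(1)$-invariant. For every $L<\infty$, its distance $r(z,t)$ from the axis satisfies
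\begin{equation}\label{expansion}
r(z,t)^2=2b|t|-\frac{b}{a}\,\frac{z^2-2a|t|}{\log|t|}+o\bigg(\frac{|t|}{\log|t|}\bigg)
\end{equation}
as $t\to-\infty$, uniformly for $|z|\leq L|t|^{1/2}$.
\end{theorem}

For the mean curvature flow, Theorem~\ref{oval} is due to \cite{ADS19,ADS20}. For nonlinear speeds, ancient solutions of oval shape were constructed by Lu--Zhou \cite{LZ} and Risa--Sinestrari \cite{RS}. We include a short version of the standard construction, to check that it yields an oval in our sense for every admissible $\gamma$. The new content is symmetry, asymptotics and uniqueness.

\begin{theorem}\label{noncollapsing}
Let $n\geq3$. Every convex, uniformly two-convex ancient $G$-flow is noncollapsing, with a constant $\alpha=\alpha(n,\gamma,\beta)$.
\end{theorem}

For the mean curvature flow, curvature pinching is known to rule out collapsing by work of Bourni--Langford--Lynch \cite{BLL} (see also Brendle--Naff \cite{BN}). For nonlinear speeds the closest work is that of Sheng and Zhu \cite{SZ}, who relate noncollapsing of a convex ancient flow to the region it sweeps out. Our proof does not use these results.

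\subsection{Overview of the proof} Section~\ref{preliminaries} lists the known results we need. They imply that at early times an oval resembles a cylinder or a bowl near each of its points. In Section~\ref{noncollapsing section} we prove Theorem~\ref{noncollapsing}. Collapsing would produce a slab as a limit, and an $L^2$-bound for the curvature prevents the two sheets of a thin slab from closing up.

In Section~\ref{symmetry section} we show that ovals are rotationally symmetric. The underlying idea, that approximate symmetry improves along necks and caps, comes from \cite{BC19,BC21,ADS20}. We implement it through a Liouville theorem and a single compactness argument.

The remainder of the proof differs from \cite{ADS19,ADS20}. It uses neither self-shrinking barriers, nor a Merle--Zaag argument, nor weighted energy estimates at the tips. We parametrise the profile curve by its slope $p$ and study the ratio $q$ of the two principal curvatures. Preserved inequalities for this ratio have been used before, for instance in \cite{ADS19,RL,RS}. In our coordinates $q$ satisfies a scalar equation which is closed up to a positive factor. In Section~\ref{asymptotics section} an explicit barrier for this equation bounds $q$ in terms of its value $\eta(t)$ on the equator. We deduce that $\eta\sim b/(a\log|t|)$.

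In Section~\ref{uniqueness section} we compare two ovals. As in \cite{ADS20}, three parameters are available: translation in space, translation in time, and scaling. We use them to make the profiles touch to second order at the equator at one very early time. The difference of their Legendre transforms solves a linear equation. Our bound for $q$ provides a supersolution which controls this difference all the way to the tips. If the difference were nonzero, a blow-up would give a nonzero quadratic polynomial vanishing to second order at a point. Section~\ref{existence section} constructs the oval and completes the proofs.

\section{Preliminaries}\label{preliminaries}

We shift time so that ancient flows are defined for $t\leq0$. To \emph{rescale about} a point $X=(x,t)$ means to move $X$ to $(0,0)$ and dilate parabolically so that $G(0,0)=1$. We write $\Delta_\gamma=\dot\gamma^{ij}\nabla_i\nabla_j$ and $|A|^2_\gamma=\dot\gamma^{ij}A_i^kA_{kj}$. A \emph{Jacobi field} is a solution of
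\[(\partial_t-\Delta_\gamma-|A|_\gamma^2)v=0.\]
Examples are $G$ and $\langle Z,\nu\rangle$, where $Z$ is any Killing field of $\R^{n+1}$.

\subsection{Known results} On a convex, uniformly two-convex flow, $\lambda/|\lambda|$ stays in a compact subset of $\Gamma$ determined by $\beta$. Hence $\Delta_\gamma$ is uniformly elliptic and $|A|$ is comparable to $G$. We use the following results.

\begin{enumerate}[(A)]
\item Let $M_t$, $t\in[-T,0]$, be convex and uniformly two-convex, with $B(y,\rho)\subset\Omega_0$. Then $|A|\leq C(\rho^{-1}+T^{-1/2})$ in $B(y,L\rho)\times[-T/2,0]$, where $C=C(n,\gamma,\beta,L)$. See \cite[Proposition~5.1]{BH} and \cite[Corollary~2.2]{Lyn}.
\item Consider a sequence of convex ancient flows which are uniformly two-convex and noncollapsing with fixed constants, and satisfy $0\in M^k_0$ and $G_k(0,0)=1$. A subsequence converges in $C^\infty_{\loc}(\R^{n+1}\times(-\infty,0])$ to a flow with the same properties \cite[Proposition~2.4]{CLV}.
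\item A convex, uniformly two-convex, noncollapsing ancient flow is either compact and strictly convex at all times, or is a shrinking round $\R\times S^{n-1}$, or is a bowl \cite[Theorem~1.1, Lemmas~2.5 and~2.15]{CLV}.
\item Compact strictly convex flows contract to round points in finite time \cite{And94,And07}. If a compact flow as in (C) satisfies $\lambda_1\geq\varepsilon H$ at a sequence of times tending to $-\infty$, for a fixed $\varepsilon>0$, then it is a shrinking sphere. This follows from preservation of pinching and \cite[Theorem~1.7]{LL}; see the proof of \cite[Lemma~3.3]{CLV}.
\item The bowl of speed $1/2$ is the graph of an entire function $\zeta(r)$ with $\zeta'(r)=r/(2b)-2a/r+o(1/r)$ as $r\to\infty$ \cite[Proposition~A.1]{CLV}.
\end{enumerate}

We refer to shrinking cylinders and bowls as \emph{models}.

\begin{lemma}\label{models}
Let $M_t$ be an oval and let $X_k=(x_k,t_k)$ be points on it with $t_k\to-\infty$. After rescaling about $X_k$, a subsequence converges smoothly to a model.
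\end{lemma}
\begin{proof}
A limit exists by (B). If it is not a model then it is compact and strictly convex by (C). In that case $\lambda_1\geq\varepsilon H$ on all of $M_{t_k}$ for large $k$, and (D) shows that $M_t$ is a shrinking sphere.
\end{proof}

\subsection{Hypersurfaces of revolution} Consider a convex flow which is rotationally symmetric about the $z$-axis, with radius $r(z,t)$. Set
\[p:=-r_z,\qquad q:=\frac{rp_z}{1+p^2},\qquad f(q):=\gamma(q,1,\dots,1).\]
The rotational principal curvature is $\lambda=r^{-1}(1+p^2)^{-1/2}$, and the meridian has curvature $q\lambda$. Thus $G=\lambda f(q)$, and the flow equation reads
\begin{equation}\label{r equation}
rr_t=-f(q).
\end{equation}
We have $f(0)=b$, $f'(0)=a$ and $f'>0$. Euler's identity gives $f-qf'>0$.

On a bowl of speed $V$, \eqref{r equation} becomes $Vr|p|=f(q)$. By scale invariance $q=q_B(|p|)$ for a function $q_B$ which does not depend on $V$. Inserting (E) gives $f(q)=b+4ab^2r^{-2}+o(r^{-2})$ and $|p|=(2b+o(1))/r$ when $V=1/2$. Therefore
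\begin{equation}\label{qB}
q_B(p)=(1+o(1))p^2\quad\text{as } p\to0.
\end{equation}
The tip is umbilic, so $q_B$ is continuous on $[0,\infty]$ with $q_B(0)=0$ and $q_B(\infty)=1$.

Now suppose that $M_t$ is compact and strictly convex, with tips at $z_-(t)<z_+(t)$. Then $p$ is a coordinate on $(z_-,z_+)$ with range $\R$. Define the Legendre transform
\[h(p,t):=\max_z\,(r(z,t)+pz).\]
Regarding $z$, $r$ and $q$ as functions of $(p,t)$, we have
\begin{equation}\label{h equation}
z=h_p,\qquad r=h-ph_p,\qquad q=\frac{r}{(1+p^2)h_{pp}},\qquad h_t=-\frac{f(q)}{r}.
\end{equation}
In particular,
\begin{equation}\label{r_p}
\partial_p\log r=-\frac{p}{(1+p^2)q}.
\end{equation}
The linearisation of $-f(q)/r$ with respect to $h$ is
\begin{equation}\label{linearisation}
\mathcal Lw=r^{-2}\Big[(1+p^2)q^2f'\,w_{pp}-(f-qf')(pw_p-w)\Big].
\end{equation}
The \emph{equator} is the set where $p=0$. We write $z_0(t)$, $R(t)$ and $\eta(t)>0$ for the values of $z$, $r$ and $q$ there. By \eqref{h equation},
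\begin{equation}\label{R equation}
(R^2)'=-2f(\eta).
\end{equation}

\begin{lemma}\label{q lemma}
As a function of $(p,t)$, the ratio $q$ satisfies
\begin{equation}\label{q equation}
r^2q_t=(1+p^2)q^2\big(f'q_{pp}+f''q_p^2\big)-(f-3qf')\,pq_p+\frac{2fp^2(1-q)}{1+p^2}.
\end{equation}
\end{lemma}
\begin{proof}
Let $B:=f'q_p+\frac{fp}{(1+p^2)q}$. From \eqref{h equation} and \eqref{r_p} we get
\[h_{tp}=-\frac Br,\qquad h_{tpp}=-\frac1r\bigg(B_p+\frac{pB}{(1+p^2)q}\bigg).\]
At fixed $p$ we have $r_t=h_t-ph_{tp}=(pB-f)/r$. Since $q_t/q=r_t/r-h_{tpp}/h_{pp}$, it follows that
\[r^2q_t=-qf+2pqB+(1+p^2)q^2B_p.\]
Now insert $2pqB=2f'qpq_p+2fp^2/(1+p^2)$ and
\[(1+p^2)q^2B_p=(1+p^2)q^2(f'q_{pp}+f''q_p^2)-(f-qf')pq_p+qf\,\frac{1-p^2}{1+p^2}.\qedhere\]
\end{proof}

\section{Noncollapsing}\label{noncollapsing section}

In this section $n\geq3$, and we prove Theorem~\ref{noncollapsing}. The first step does not involve the flow.

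\begin{lemma}\label{no slab}
Let $\Omega_k$ be convex domains whose boundaries $M_k$ are smooth and satisfy $\lambda_1+\lambda_2\geq\beta H>0$. Then $\Omega_k$ cannot converge, in the local Hausdorff sense, to the slab between two parallel hyperplanes.
\end{lemma}
\begin{proof}
On $M_k$ we have $\lambda_{n-1}\geq\lambda_2\geq\beta H/2$, so $H^2\leq C\lambda_{n-1}\lambda_n$. By convexity the map $(x,s)\mapsto x+s\nu(x)$ is injective for $s\geq0$, and its Jacobian is at least $s^2\lambda_{n-1}\lambda_n$. Applying it to $x\in M_k\cap B(0,L)$ and $s\in[0,L]$ gives the scale-invariant bound
\begin{equation}\label{L2}
\int_{M_k\cap B(0,L)}H^2\leq C(n,\beta)L^{n-2}.
\end{equation}

Suppose that $\Omega_k\to\{|x_{n+1}|<d\}$, and write $x=(x',x_{n+1})$. The tangent planes of $M_k$ near $(0,\pm d)$ become horizontal. Hence $\Omega_k\subset\{|x_{n+1}|\leq 2d+\varepsilon_k|x'|\}$ with $\varepsilon_k\to0$. So $\Omega_k$ is the region between the graphs of a convex and a concave function over a convex set $K_k\subset\R^n$. If $K_k=\R^n$, then the difference of these functions is positive and concave, hence constant. Both are then affine, contrary to $H>0$.

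The largest ball $B(0,\rho_k)\subset K_k$ therefore has finite radius, and $\rho_k\to\infty$. Dilate by $\rho_k^{-1}$, keeping the same notation. Now $\Omega_k\subset\{|x_{n+1}|\leq o(1)(1+|x'|)\}$. After a rotation, a subsequence of $K_k$ converges to a convex set $K$ with $B(0,1)\subset K\subset\{x_1\leq1\}$.

For $i\leq n$, the integral of $|\nu_i|$ over $M_k\cap B(0,L)$ is at most twice the area of the projection of this set along $e_i$. It thus tends to zero. For $\varphi\in C_c^\infty(\R^{n+1})$, the first variation formula gives
\[\int_{M_k}\big(\partial_1\varphi-\nu_1\langle D\varphi,\nu\rangle\big)=\int_{M_k}H\varphi\,\nu_1.\]
The right-hand side tends to zero by \eqref{L2} and the Cauchy--Schwarz inequality. Since $1-|\nu_{n+1}|\leq\sum_{i\leq n}|\nu_i|$, the left-hand side tends to $2\int_K\partial_1\varphi(x',0)\,dx'$. So the characteristic function of $K$ is independent of $x_1$, which is false.
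\end{proof}

\begin{proof}[Proof of Theorem~\ref{noncollapsing}]
Suppose the claim fails. After scaling we obtain flows $M^k_t$, $t\leq0$, with a common constant $\beta$, such that $0\in M^k_0$, $\nu_k(0,0)=e_{n+1}$ and $G_k(0,0)\to0$, and such that the largest ball in $\Omega^k_0$ touching the origin has radius $1$.

Every $\Omega^k_t$ contains $B(-e_{n+1},1)$. By (A), on compact sets the flows are radial graphs about $-e_{n+1}$ with uniformly bounded gradient, curvature and speed. In these coordinates $G_k$ is a positive solution of a linear, uniformly parabolic equation whose coefficients are locally bounded independently of $k$.

Pass to a subsequence such that $\Omega^k_0\to\Omega$. By the H\"older estimate of Krylov--Safonov \cite{KS}, we may assume that $G_k(\cdot,0)$ converges locally uniformly to a continuous function on $\partial\Omega$. Near any zero of this function, their Harnack inequality shows that $G_k\to0$ at slightly earlier times. By equicontinuity the same holds at time $0$. The zero set is therefore open and closed in $\partial\Omega$.

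Since $|A_k|\leq CG_k$, the component of $\partial\Omega$ through the origin is a hyperplane, and $M^k_0$ converges to it locally in $C^2$. Hence $\Omega$ is a slab or a halfspace. Lemma~\ref{no slab} excludes a slab. If $\Omega$ is a halfspace then $B(-2e_{n+1},2)\subset\Omega^k_0$ for large $k$, contrary to our normalisation.
\end{proof}

\section{Rotational symmetry}\label{symmetry section}

The goal of this section is the following.

\begin{proposition}\label{symmetry}
Every oval is rotationally symmetric about a fixed line.
\end{proposition}

For a line $\ell$, let $\so(\ell)\cong\so(n)$ be the space of Killing fields vanishing on $\ell$, with its standard norm. When $\ell$ is the $z$-axis, let $\mathfrak m$ be the space of Killing fields
\[Z=\mathbf a+z\mathbf b-\langle\mathbf b,x\rangle\partial_z,\qquad \mathbf a,\mathbf b\perp\partial_z.\]
Every line near $\ell$ has the form $\exp(Z)\ell$ for a small $Z\in\mathfrak m$. Its rotation fields are
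\begin{equation}\label{change of axis}
\exp(Z)_*J=J+[J,Z]+O(|Z|^2),\qquad J\in\so(\ell).
\end{equation}
Here $[J,Z]\in\mathfrak m$, and only $Z=0$ commutes with every $J$.

On a hypersurface of revolution about $\ell$, let $\omega\in S^{n-1}$ be the angular variable and let $\nu_r$ be the radial component of $\nu$. Then
\begin{equation}\label{killing}
\langle Z,\nu\rangle=\nu_r\langle\mathbf a+(z-rp)\mathbf b,\omega\rangle,\qquad J\langle Z,\nu\rangle=\langle[J,Z],\nu\rangle.
\end{equation}
We denote the space of these functions $\langle Z,\nu\rangle$, $Z\in\mathfrak m$, by $\mathcal K$.

\begin{lemma}\label{injective}
Let $U$ be a nonempty open subset of a time slice of a model with axis $\ell$. No nonzero $Z\in\mathfrak m$ is tangent to $U$. Moreover, $\ell$ is the only line whose rotation fields are all tangent to $U$.
\end{lemma}
\begin{proof}
Suppose the Killing field $J+c\,\partial_z+Z$ is tangent to $U$, where $J\in\so(\ell)$ and $Z\in\mathfrak m$. By \eqref{killing}, $\mathbf a+(z-rp)\mathbf b$ vanishes on an interval. We have
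\begin{equation}\label{normal line}
(z-rp)_z=(1+p^2)(1-q).
\end{equation}
On the cylinder $q=0$. On the bowl $q$ cannot equal $1$ on an interval, because $G$ is not constant there. Hence $Z=0$. If in addition the field has a zero, then $c=0$. Both claims follow.
\end{proof}

For a point $X=(x,t)$ on a flow, define
\[\mathcal P(X):=\big\{(y,s):y\in M_s,\ |y-x|<\Lambda G(X)^{-1},\ t-G(X)^{-2}<s\leq t\big\}.\]
On all models $rG$ and $|rr_t|$ are uniformly bounded, and on a bowl $|rr_z|\leq C/V\leq C/G$. We can therefore fix $\Lambda=\Lambda(n,\gamma)$ so that on every model $rG\leq\Lambda/2$, and $\mathcal P(X)$ contains all points in its time interval with $|z-z(x)|<G(X)^{-1}$.

\subsection{A Liouville theorem}

\begin{lemma}\label{Liouville}
Let $v$ be a Jacobi field on a model, defined for $t\leq0$, whose average over every orbit $S^{n-1}$ is zero. Suppose there is a constant $C$ such that, for every point $Y$, some $v_Y\in\mathcal K$ satisfies $|v-v_Y|\leq C/G(Y)$ in $\mathcal P(Y)$. Then $v\in\mathcal K$.
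\end{lemma}
\begin{proof}
Expand $v$ in spherical harmonics. The coefficient $\varphi$ of a harmonic of degree $l\geq1$ solves
\[\mathcal J_l\varphi:=(\partial_t-\Delta_\gamma-|A|^2_\gamma)\varphi+l(l+n-2)\dot\gamma^2r^{-2}\varphi=0.\]
Here $\dot\gamma^1$ and $\dot\gamma^2$ refer to the meridian and to a rotational direction, respectively. If $l\geq2$, then $|\varphi|\leq C/G$.

\emph{The cylinder.} Here $r^2=2b(t_0-t)$ with $t_0>0$, and
\[\varphi_t=a\varphi_{zz}-\frac{\kappa_l}{t_0-t}\varphi,\qquad\kappa_l:=\frac{l(l+n-2)-(n-1)}{2(n-1)}.\]
For $l\geq2$ we have $\kappa_l>1/2$. The function $(t_0-t)^{-\kappa_l}\varphi$ solves the heat equation and tends to zero uniformly as $t\to-\infty$, so it vanishes. For $l=1$, $\varphi$ itself solves the heat equation. The hypothesis and interior estimates give $|\varphi_{zz}|\leq C(t_0-t)^{-1/2}$, so $\varphi_{zz}=0$ in the same way. Thus $\varphi$ is affine in $z$ and independent of $t$, and $v\in\mathcal K$.

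\emph{The bowl.} Let the velocity be $V\partial_z$. Let $\mathcal D=\partial_t+V\partial_z^\top\cdot\nabla$ be the time derivative in the frame moving with the bowl. It maps Jacobi fields to Jacobi fields. It sends the function in \eqref{killing} to $V\nu_r\langle\mathbf b,\omega\rangle$, so $\mathcal D^2$ annihilates $\mathcal K$. Since $G\leq V$, interior estimates for $v-v_Y$ at the scale $1/G(Y)$ give
\[|\mathcal D^2v|\leq CG,\qquad|\mathcal D^3v|\leq CG^2.\]

The function $\mathcal D^3v/G$ is bounded, and it tends to zero at spatial infinity uniformly in $t$. It solves a parabolic equation with no zeroth order term, whose coefficients are time-independent in the moving frame. If it were nonzero, a limit of its time translates would attain a nonzero extremum, contradicting the strong maximum principle. So in the moving frame $v$ is a polynomial in $t$ of degree at most two.

Let $l=1$. Every stationary solution $\varphi$ is a multiple of $\nu_r$. To see this, choose $c$ so that $\varphi=c\nu_r$ at a given radius $r_0$. The maximum principle for $(\varphi-c\nu_r)\omega_1/G$ on the compact cap $\{r\leq r_0\}$ shows that $\varphi=c\nu_r$ there.

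For our coefficient $\varphi$ it follows that $\mathcal D^2\varphi=c\nu_r$. Since $\mathcal D^2\varphi=O(G)$ and $\nu_r\to1$ at infinity, $c=0$. Hence $\mathcal D\varphi$ is stationary, and so is a multiple of $\nu_r$. After subtracting an element of $\mathcal K$ from $v$, we find that $\varphi$ is stationary, and so is also a multiple of $\nu_r$. The degree one part of $v$ thus lies in $\mathcal K$.

Let $l\geq2$. Then $\varphi$ is a polynomial in $t$ bounded by $C/G$, so it is stationary. It is $O(r^2)$ at the tip and $O(r)$ at infinity. Put $\theta=n/(n-1)$. Using $(\partial_t-\Delta_\gamma)r=-(n-1)\dot\gamma^2/r$ and $\mathcal J_1\nu_r=0$, we compute
\begin{align*}
\mathcal J_lr^\theta&=r^{\theta-2}\Big[(l(l+n-2)-n)\dot\gamma^2-\theta(\theta-1)\dot\gamma^1|\nabla r|^2-r^2|A|_\gamma^2\Big],\\
\mathcal J_l\nu_r&=(l(l+n-2)-(n-1))\dot\gamma^2r^{-2}\nu_r.
\end{align*}
At infinity $\dot\gamma^2\to b/(n-1)$, $|\nabla r|\to0$ and $r^2|A|^2_\gamma\to b$. The bracket is therefore bounded, and its limit is at least $b/(n-1)$. Also $\mathcal J_l\nu_r$ is positive, and is at least $c/r$ near the tip. So for a large constant $K$, the function $\psi=r^\theta+K\nu_r$ satisfies $\mathcal J_l\psi>0$ wherever $r>0$. The ratio $\varphi/\psi$ tends to zero at the tip and at infinity, and it has neither a positive maximum nor a negative minimum. Hence $\varphi=0$.
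\end{proof}

\subsection{Improvement of symmetry}

\begin{proof}[Proof of Proposition~\ref{symmetry}]
For a point $X=(x,t)$ on the oval and a line $\ell$, consider the scale-invariant quantity
\[e(X,\ell):=G(X)\sup\big\{|\langle J,\nu\rangle(Y)|:Y\in\mathcal P(X),\ J\in\so(\ell),\ |J|=1\big\}.\]
Let $e(X)$ be its minimum over the lines meeting $\bar B(x,\Lambda/G(X))$, and let $\ell(X)$ be a minimiser. By Lemma~\ref{models}, $e(X)\to0$ uniformly as $t\to-\infty$.

\emph{Step 1: comparison of axes.} Consider rescalings $M^k$ converging to a model $N$, as in Lemma~\ref{models}. If $Y_k\in M^k$ converges to $Y\in N$, then $\ell(Y_k)$ converges to the axis of $N$ by Lemma~\ref{injective}.

Suppose also that $Y_k'\to Y'$ and that $\mathcal P(Y)\cap\mathcal P(Y')$ has interior points. Write $\ell(Y'_k)=\exp(Z_k)\ell(Y_k)$, where $Z_k\to0$ lies in the space $\mathfrak m$ belonging to $\ell(Y_k)$. By \eqref{change of axis}, on the overlap we have
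\[|\langle[J,Z_k],\nu_k\rangle|\leq C\big(e(Y_k)+e(Y_k')+|Z_k|^2\big)\]
for all unit $J\in\so(\ell(Y_k))$. By Lemma~\ref{injective} the supremum of the left-hand side is at least $c|Z_k|$ for large $k$. Therefore
\begin{equation}\label{axes}
|Z_k|\leq C\big(e(Y_k)+e(Y'_k)\big).
\end{equation}

\emph{Step 2: $e$ vanishes at all sufficiently early times.} If not, there are points $X_k=(x_k,t_k)$ with $t_k\to-\infty$ and
\[e_k:=e(X_k)\geq\tfrac12\sup_{t\leq t_k}e>0.\]
Rescale about $X_k$, and apply a rigid motion taking $\ell(X_k)$ to the $z$-axis $\ell$ and $x_k$ into $\{z=0\}$. A subsequence converges to a model $N$ with axis $\ell$.

Given $Y\in N$, choose $Y_k\to Y$ with the same time coordinate as $Y$. Applying \eqref{axes} along a finite chain of points from the base point to $Y$, we obtain $\ell(Y_k)=\exp(Z_k)\ell$ with $|Z_k|\leq C(Y)e_k$. By \eqref{change of axis}, for each unit $J\in\so(\ell)$ the Jacobi fields $e_k^{-1}\langle J,\nu_k\rangle$ are locally bounded. A subsequence therefore converges smoothly to a Jacobi field $v_J$ on $N$. If $Z_Y$ is a limit point of $Z_k/e_k$, then $e(Y_k)\leq2e_k$ gives
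\[|v_J+\langle[J,Z_Y],\nu\rangle|\leq 2/G(Y)\quad\text{in }\mathcal P(Y).\]

Write $M^k$ as the normal graph of a function $w_k$ over larger and larger parts of $N$. The graph parametrisation and the symmetry of $N$ give the identity $\langle J,\nu_k\rangle=-(Jw_k)\langle\nu,\nu_k\rangle$. Hence $e_k^{-1}Jw_k\to-v_J$. In particular $v_J$ has zero average on orbits, and Lemma~\ref{Liouville} gives $v_J\in\mathcal K$.

Let $\bar w_k$ be the average of $w_k$ over orbits. Integrating along the orbits, we see that $e_k^{-1}(w_k-\bar w_k)$ converges to a function $w$ with zero average and $Jw=-v_J$. For a suitably normalised orthogonal basis $J_\alpha$ of $\so(\ell)$,
\[\Delta_{S^{n-1}}w=\sum_\alpha J_\alpha J_\alpha w=-\sum_\alpha J_\alpha v_{J_\alpha}\in\mathcal K.\]
The elements of $\mathcal K$ are spherical harmonics of degree one, so $w=\langle Z,\nu\rangle$ for some $Z\in\mathfrak m$. By \eqref{change of axis} and \eqref{killing}, the rotation fields about $\exp(e_kZ)\ell$ have normal components
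\[e_k\big(v_J+Jw+o(1)\big)=o(e_k)\]
on $\mathcal P(X_k)$. Thus $e(X_k)=o(e_k)$, a contradiction.

\emph{Step 3.} By Step 2 and \eqref{axes}, the line $\ell(X)$ is locally constant, and hence constant, at sufficiently early times. Otherwise we could apply \eqref{axes} to pairs of arbitrarily close points with different axes. So $M_t$ is rotationally symmetric about this line at early times. Uniqueness of compact solutions extends the symmetry to all times.
\end{proof}

\section{Sharp asymptotics at the equator}\label{asymptotics section}

Let $M_t$ be an oval. It is strictly convex by (C), and we may take the $z$-axis as its axis of symmetry. In this section we prove the following, where $r$ and $q$ are functions of $(p,t)$.

\begin{proposition}\label{asymptotics}
There is a constant $p_1=p_1(n,\gamma)>0$ such that the following statements hold as $t\to-\infty$.
\begin{enumerate}[(i)]
\item $R^2=(2b+o(1))|t|$, $\ z_0=o(|t|^{1/2})$, and $\eta=(1+o(1))\,b/(a\log|t|)$.
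\item $q\leq\sqrt{\eta(\eta+|p|)}+8p^2$ for $|p|\leq p_1$.
\item $q$ is uniformly bounded, and $\sup_{|p|\geq p_2}r^2|p|=o(|t|)$ for each $p_2>0$.
\item $M_t\subset B(0,C|t|^{1/2}\log|t|)$.
\item For every sequence $t_k\to-\infty$, with $\eta_k=\eta(t_k)$,
\[|t_k|^{-1/2}r(\eta_k\xi,|t_k|t)\to\sqrt{2b|t|},\qquad\eta_k^{-1}q(\eta_k\xi,|t_k|t)\to1\]
in $C^\infty_{\loc}(\R\times(-\infty,-1])$, as functions of $(\xi,t)$.
\end{enumerate}
\end{proposition}

\subsection{A barrier for the curvature ratio}

\begin{lemma}\label{q to qB}
We have $\sup_p|q(p,t)-q_B(|p|)|\to0$ as $t\to-\infty$. Consequently $\eta\to0$ and $R^2/|t|\to2b$.
\end{lemma}
\begin{proof}
Rescale about any sequence of points with $t_k\to-\infty$, and extract a model using Lemma~\ref{models}. The axes stay at bounded distance from the base points, since otherwise the region bounded by the model would contain a half-plane in its closure. By Lemma~\ref{injective} they converge to the axis of the model. The values of $|p|\in[0,\infty]$ and $q$ at the base points then converge to those on the model, where $q=q_B(|p|)$. The last claim follows from \eqref{R equation}.
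\end{proof}

\begin{lemma}\label{barrier}
There are $p_1,\delta>0$ depending only on $n$ and $\gamma$, and a time $T<0$, with the following property. Let $t_0\leq T$ and $\mu(t)=\mu_0(t/t_0)^\delta$. If $\eta(t)\leq\mu(t)$ for all $t\leq t_0$, then
\[q\leq\sqrt{\mu(\mu+|p|)}+8p^2\qquad\text{for }|p|\leq p_1,\ t\leq t_0.\]
\end{lemma}
\begin{proof}
Let $p_1\leq1/32$ be small. By \eqref{qB} and Lemma~\ref{q to qB} we can choose $T$ so that $R^2\leq3b|t|$ and $q<3p_1^2$ for $|p|\leq p_1$ and $t\leq T$. For small $p_1$ we then have $f\leq2b$, $f'\geq a/2$ and $f-3qf'\geq b/2$ in this region.

It suffices to treat $p\geq0$. Increasing $\mu_0$ slightly, we may assume $\eta<\mu$. Put
\[\varphi=\sqrt{\mu(\mu+p)},\qquad\bar q=\varphi+8p^2.\]
Then $q<\bar q$ at $p=0$, at $p=p_1$, and at all sufficiently early times, because $\mu\to\infty$. If the claim fails, there is a first time at which $q=\bar q$ at some $p\in(0,p_1)$. At that point
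\[q_p=\frac{\mu}{2\varphi}+16p\in[0,1],\qquad q_{pp}\leq-\frac{\mu^2}{4\varphi^3}+16,\qquad q\geq\varphi.\]
Inserting these into \eqref{q equation} gives
\[r^2q_t\leq-\frac{a\mu^2}{8\varphi}-\frac{b\mu p}{4\varphi}-8bp^2+4bp^2+Cq^2.\]
Let $c=\min\{a/8,b/4\}$. Since $(\mu^2+\mu p)/\varphi=\varphi$, the right-hand side is at most $-cq+Cq^2$. This is at most $-cq/2$ if $p_1$ is small. On the other hand $\mu\,\partial\varphi/\partial\mu\leq\varphi$, so
\[r^2q_t\geq r^2\bar q_t\geq-\delta\frac{r^2}{|t|}\varphi\geq-3b\delta q.\]
This is a contradiction if $\delta<c/(6b)$.
\end{proof}

\subsection{The blow-up at the equator} In the next two lemmas $r$, $p$ and $q$ are functions of $(z,t)$. Given $t_k\to-\infty$, set $\eta_k=\eta(t_k)$ and
\[r_k(z,t):=|t_k|^{-1/2}r\big(z_0(t_k)+|t_k|^{1/2}z,|t_k|t\big),\qquad t\leq-1.\]
Let $p_k$ and $q_k$ be the associated slope and curvature ratio. The normal of a bowl is nowhere orthogonal to its axis. So Lemmas~\ref{models} and~\ref{q to qB} show that $r_k\to\sqrt{2b|t|}$ in $C^\infty_{\loc}(\R\times(-\infty,-1])$.

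Call a time $t_0$ \emph{good} if $|t|^{-\delta}\eta(t)\leq|t_0|^{-\delta}\eta(t_0)$ for all $t\leq t_0$. At a good time $t_0\leq T$, Lemma~\ref{barrier} applies with $\mu_0=\eta(t_0)$.

\begin{lemma}\label{blow-up}
All sufficiently early times are good. For every sequence $t_k\to-\infty$,
\begin{equation}\label{p limit}
\eta_k^{-1}p_k\to z/\sqrt{2b|t|}\quad\text{in }C^\infty_{\loc}(\R\times(-\infty,-1]).
\end{equation}
Moreover, $|t|\eta'/\eta\to0$ and $z_0=o(|t|^{1/2})$ as $t\to-\infty$.
\end{lemma}
\begin{proof}
Assume first that the times $t_k$ are good. On compact sets $p_k\to0$, so for large $k$ Lemma~\ref{barrier} gives
\begin{equation}\label{q_k bound}
0\leq q_k\leq\sqrt{\eta_k|t|^\delta(\eta_k|t|^\delta+|p_k|)}+8p_k^2.
\end{equation}
In particular $0\leq\partial_zp_k\leq C(\eta_k+|p_k|)$ on compact sets. So at each time the values of $\eta_k+|p_k|$ on a bounded interval are all comparable.

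Fix a smooth $\chi\geq0$ supported in $[-1,1]$ with integral $1$, and let $I_k(t)=\int\chi p_k\,dz$. By \eqref{r equation} we have $\partial_tp_k=\partial_z(f(q_k)/r_k)$. Hence
\[|I_k'|=\bigg|\int\Big(b\chi\frac{p_k}{r_k^2}-\chi'\,\frac{f(q_k)-b}{r_k}\Big)dz\bigg|\leq C(\eta_k+|I_k|)\]
on bounded time intervals. Since $p_k(0,-1)=0$, we have $|I_k(-1)|\leq C\eta_k$. Gronwall's inequality now shows that $p_k/\eta_k$ is locally bounded.

Expanding $\partial_z(f(q_k)/r_k)$, we see that $p_k$ solves a linear homogeneous equation. Its coefficients converge smoothly to those of $\partial_t-a\partial_z^2-1/(2|t|)$. So a subsequence of $\sqrt{2b|t|}\,p_k/\eta_k$ converges smoothly to a solution $u$ of $u_t=au_{zz}$, and $q_k/\eta_k\to u_z$. We have $u(0,-1)=0$ and $u_z(0,-1)=1$. By \eqref{q_k bound},
\[0\leq u_z\leq C(t)(1+|u|)^{1/2}.\]
Thus $u_z$ grows at most linearly in $z$, locally uniformly in $t$.

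For $s<t$, the function $u_z(\cdot,t)$ is therefore the convolution of $u_z(\cdot,s)\geq0$ with the heat kernel. It follows that $u_z>0$ and that $\log u_z+z^2/(4a(t-s))$ is convex in $z$. Letting $s\to-\infty$, we find that $\log u_z$ is convex. A convex function with at most logarithmic growth is constant. Hence $u_{zz}=0$ and $u=z$, which is \eqref{p limit}.

By \eqref{p limit} and the implicit function theorem, the equator of the rescaled flow converges to $z=0$ in $C^1_{\loc}((-\infty,-1])$. The value of $q_k/\eta_k$ on it converges to $1$ in the same sense. So along good times,
\begin{equation}\label{slow}
|t|\eta'/\eta\to0,\qquad|t|^{1/2}z_0'\to0.
\end{equation}

The positive function $g=|t|^{-\delta}\eta$ tends to zero as $t\to-\infty$, so there are arbitrarily early good times. By \eqref{slow}, $g'>0$ at every sufficiently early good time. The set of such times is therefore closed, and contains an interval to the right of each of its points. Hence all sufficiently early times are good. Integrating the second limit in \eqref{slow} gives $z_0=o(|t|^{1/2})$.
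\end{proof}

\begin{lemma}\label{rate}
As $t\to-\infty$ we have $\eta(t)\log|t|\to b/a$.
\end{lemma}
\begin{proof}
Write $y=z/|t|^{1/2}$. By Lemmas~\ref{barrier} and~\ref{blow-up}, as long as $|p|\leq\eta^{2/3}$ and $r\geq R/2$ we have $q\leq C\sqrt{\eta(\eta+|p|)}$. This gives $|\partial_y(p/\eta)|\leq C(1+|p|/\eta)^{1/2}$. Integrating from the equator, a continuity argument shows that
\begin{equation}\label{domination}
|p|\leq C\eta(1+|y|)^2,\qquad q\leq C\eta(1+|y|)\qquad\text{for }|y|\leq2\eta^{-1/10}.
\end{equation}

Let $\psi=r^2/2+bt$. Then $\psi_t=b-f(q)$ and $\psi_{zz}=p^2-(1+p^2)q$, so
\[E:=\psi_t-a\psi_{zz}=-ap^2-\tfrac12f''(0)q^2+O(q^3+qp^2).\]
By Lemma~\ref{blow-up}, locally uniformly in $y$,
\[\eta^{-1}\psi_{zz}\to-1,\qquad\eta^{-2}E\to-\frac{a}{2b}y^2-\frac12f''(0).\]
By \eqref{domination}, both quantities are bounded by a fixed polynomial in $|y|$ for $|y|\leq2\eta^{-1/10}$.

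Let $\Phi=(4\pi a|t|)^{-1/2}e^{-z^2/(4a|t|)}$, so that $\Phi_t+a\Phi_{zz}=0$. Let $\chi=\chi_0(\eta^{1/10}y)$, where $\chi_0$ is a smooth cutoff function equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. Define
\[I(t):=-\int\psi\,\chi\,\Phi_{zz}\,dz.\]
We have $|\psi|\leq C|t|$, and $|\chi_t|\leq C/|t|$ by \eqref{slow}. Terms containing derivatives of $\chi$ are supported where $|y|\geq\eta^{-1/10}$, and there the Gaussian factor is smaller than any power of $\eta$. Integration by parts and dominated convergence now give
\begin{align*}
I&=-\int\psi_{zz}\chi\Phi\,dz+O(\eta^3)=(1+o(1))\eta,\\
I'&=-\int E\chi\Phi_{zz}\,dz+O\Big(\frac{\eta^3}{|t|}\Big)=\Big(\frac ab+o(1)\Big)\frac{\eta^2}{|t|}.
\end{align*}
In the second line we used $\int\Phi_{zz}\,dz=0$ and $\int z^2\Phi_{zz}\,dz=2$. Thus $(1/I)'=(a/b+o(1))(\log|t|)'$, and the claim follows by integration.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{asymptotics}]
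Parts (i) and (ii) are contained in Lemmas~\ref{q to qB}--\ref{rate}. Part (v) follows from \eqref{p limit} by changing variables from $z$ to $\xi=p_k/\eta_k$.

For (iii), Lemma~\ref{q to qB} shows that $q$ is bounded. By \eqref{qB} the integral $\int_0^{p_2}p\,dp/q_B(p)$ diverges. So \eqref{r_p} and Fatou's lemma give $r(\pm p_2,t)/R(t)\to0$. There is also a constant $p_3$ such that $q\leq2$ for $|p|\geq p_3$ at early times. In that range $r^2\sqrt{1+p^2}$ is nonincreasing in $|p|$, by \eqref{r_p}. Since $r$ is decreasing in $|p|$, we obtain
\[\sup_{|p|\geq p_2}r^2|p|\leq C\max r(\pm p_2,t)^2=o(|t|).\]

For (iv), \eqref{p limit} gives $|p|\geq c\eta$ at $z=z_0\pm|t|^{1/2}$. By concavity of $r$, the tips lie within distance $|t|^{1/2}+R/(c\eta)$ of $z_0$. Now use (i).
\end{proof}

\section{Uniqueness of ovals with rotational symmetry}\label{uniqueness section}

Let $M^1_t$ and $M^2_t$ be ovals which are rotationally symmetric about the $z$-axis. From now on $r$ and $q$ are functions of $(p,t)$.

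\begin{proposition}\label{uniqueness}
The flows $M^1_t$ and $M^2_t$ are equivalent.
\end{proposition}

\subsection{Matching the equators} The functions $\eta^1$ and $\eta^2$ are continuous and positive, and tend to zero as $t\to-\infty$. So there are times $t^i_k\to-\infty$ with
\[\eta^1(t_k^1)=\eta^2(t^2_k)=:\eta_k\to0.\]
For each $k$, translate and rescale $M^i$ so that the time $t^i_k$ becomes $-1$, and so that at this time $R^2=2b$ and $z_0=0$. Let $h^1$ and $h^2$ be the Legendre transforms of the new flows, defined for $t\leq-1$. We suppress their dependence on $k$. By \eqref{h equation}, the difference $w=h^1-h^2$ satisfies
\begin{equation}\label{contact}
w=w_p=w_{pp}=0\quad\text{at }(p,t)=(0,-1).
\end{equation}
We will show that $w\equiv0$ when $k$ is large.

Below, $o(1)$ denotes a quantity tending to zero as $k\to\infty$, uniformly for $t\leq-1$. By Proposition~\ref{asymptotics}(i), the new time $t$ corresponds to the old time $(1+o(1))|t^i_k|t$. Hence both flows satisfy $R^2=(2b+o(1))|t|$ and $\eta=(1+o(1))\mu$, where
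\[\mu(t):=\Big(\eta_k^{-1}+\frac ab\log|t|\Big)^{-1}.\]
Note that $|t|\mu'/\mu=a\mu/b=o(1)$.

Let $\mathcal L_s$ be the operator \eqref{linearisation} associated with $sh^1+(1-s)h^2$. Then
\[w_t=\bar{\mathcal L}w,\qquad\bar{\mathcal L}:=\int_0^1\mathcal L_s\,ds.\]
By \eqref{h equation}, $r$ and $r/q$ are linear in $h$. So the values of $r$ and $q$ for the interpolated function lie between their values for $h^1$ and $h^2$. Proposition~\ref{asymptotics} therefore gives, for large $k$ and all $s\in[0,1]$,
\begin{gather}
r^2\leq\tfrac52b|t|,\qquad q\leq C,\qquad\sup_{|p|\geq p_2}r^2|p|=o(1)|t|\quad\text{for each }p_2>0,\label{bounds 1}\\
q\leq2\sqrt{\mu(\mu+|p|)}+8p^2\quad\text{for }|p|\leq p_1.\label{bounds 2}
\end{gather}

\subsection{An inner-outer estimate} The next lemma controls $w$ everywhere by its values near the equator.

\begin{lemma}\label{inner-outer}
There is a constant $K=K(n,\gamma)$ such that the following holds for large $k$. The number
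\[N:=\sup\big\{|t|^{-3/4}|w(p,t)|:|p|\leq K\mu(t),\ t\leq-1\big\}\]
is finite and attained, and for all $p\in\R$ and $t\leq-1$,
\[|w(p,t)|\leq N|t|^{3/4}\max\Big\{1,\Big(\frac{p}{K\mu(t)}\Big)^4\Big\}.\]
\end{lemma}
\begin{proof}
For $0<p_2\leq p_1$ define the $C^1$ function
\[W(p):=\begin{cases}p^4,&|p|\leq p_2,\\4p_2^3|p|-3p_2^4,&|p|\geq p_2.\end{cases}\]
Note that $W\leq p^4$. We claim that if $p_2$ is small and $K$ is large, then for large $k$
\begin{equation}\label{W inequality}
\mathcal L_sW\leq-W/|t|\qquad\text{for }|p|\geq K\mu.
\end{equation}

If $K\mu\leq|p|\leq p_2$, then \eqref{bounds 2} gives $q/|p|\leq2(K^{-2}+K^{-1})^{1/2}+8p_2$. This is as small as we like. So we can fix $p_2$ and $K$ such that
\[r^2\mathcal L_sW=\Big(12(1+p^2)f'\frac{q^2}{p^2}-3(f-qf')\Big)W\leq-\frac52bW.\]
Together with $r^2\leq\frac52b|t|$ this gives \eqref{W inequality}. If $|p|\geq p_2$, then by \eqref{bounds 1},
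\[r^2\mathcal L_sW=-3p_2^4(f-qf')\leq-c,\qquad r^2W/|t|=o(1),\]
where $c>0$ is independent of $k$. This proves the claim. At $|p|=p_2$ it holds with either one-sided second derivative.

Set $U:=|t|^{3/4}W/(K\mu)^4$. For large $k$ and $|p|\geq K\mu$,
\[U_t=-\Big(\frac34+\frac{4a}{b}\mu\Big)\frac{U}{|t|}>-\frac U{|t|}\geq\bar{\mathcal L}U.\]

Now fix such a $k$. By Proposition~\ref{asymptotics}(iv),
\[|w|\leq C_k(1+|p|)\,|t|^{1/2}\log(1+|t|).\]
Hence $N$ is finite and attained. In the region $|p|\geq K\mu$ we have $U\geq c_k(1+|p|)|t|^{3/4}$, so $|w|/U\to0$ uniformly there as $t\to-\infty$. On the boundary $|p|=K\mu$ we have $|w|\leq NU$. Moreover,
\begin{equation}\label{tip}
h^i(p,t)-pz^i_\pm(t)\to0\quad\text{as }p\to\pm\infty,
\end{equation}
locally uniformly in $t$, since this difference lies between $0$ and $r^i(p,t)$. So $w/U$ extends continuously to $p=\pm\infty$.

Suppose that $m:=\sup|w|/U>N$, where the supremum is over $|p|\geq K\mu$. It is attained at some $(p,t)$ with $K\mu(t)<|p|\leq\infty$. Replacing $w$ by $-w$ if necessary, we may assume $w/U=m$ there.

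If $|p|=\infty$, then by \eqref{tip} the linear terms of $w$ and $mU$ cancel at that end. So $w-mU$ tends to $3mp_2^4|t|^{3/4}(K\mu)^{-4}>0$, contradicting $w\leq mU$. If $p$ is finite, then at this point $w=mU$, $w_p=mU_p$, $w_{pp}\leq mU_{pp}$ and $w_t\geq mU_t$. This gives
\[w_t=\bar{\mathcal L}w\leq m\bar{\mathcal L}U<mU_t\leq w_t,\]
which is again a contradiction. Hence $|w|\leq NU$ for $|p|\geq K\mu$, and the lemma follows.
\end{proof}

\subsection{Vanishing of the difference}

\begin{proof}[Proof of Proposition~\ref{uniqueness}]
Suppose that $w\not\equiv0$ for infinitely many $k$. By Lemma~\ref{inner-outer} the corresponding numbers $N=N_k$ are positive. Let $s_k\leq-1$ be a time at which $N_k$ is attained, and define
\[\hat w_k(\xi,t):=N_k^{-1}|s_k|^{-3/4}\,w\big(\mu(s_k)\xi,|s_k|t\big),\qquad t\leq\tau_k:=-1/|s_k|.\]
Then $|\hat w_k(\xi_k,-1)|=1$ for some $|\xi_k|\leq K$. Pass to a subsequence such that $\tau_k\to\tau\in[-1,0]$.

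Since $|t|\mu'/\mu=o(1)$, the ratio $\mu(|s_k|t)/\mu(s_k)$ tends to $1$ locally uniformly for $t<0$. So Lemma~\ref{inner-outer} bounds $\hat w_k$ locally. We apply Proposition~\ref{asymptotics}(v) to both ovals, based at the old times corresponding to $|s_k|\bar t$. Here $\bar t=\tau_k$ if $\tau<0$, and $\bar t<0$ is arbitrary if $\tau=0$. It shows that the coefficients of the equation for $\hat w_k$ converge smoothly.

By Schauder estimates, a subsequence of $\hat w_k$ converges smoothly to a solution $\hat w\not\equiv0$ of
\[\hat w_t=\frac{1}{2b|t|}\big(a\hat w_{\xi\xi}-b\xi\hat w_\xi+b\hat w\big)\]
on $\R\times(-\infty,\tau)$. If $\tau<0$, the convergence holds up to the final time. The limit satisfies
\begin{equation}\label{growth}
|\hat w|\leq|t|^{3/4}\max\{1,(\xi/K)^4\}.
\end{equation}

Let $H_j$ be the Hermite polynomial of degree $j$ for the weight $e^{-b\xi^2/(2a)}$, so that $aH_j''-b\xi H_j'=-bjH_j$. Testing the equation against $H_j$ with this weight shows that the $j$-th coefficient of $\hat w(\cdot,t)$ equals $c_j|t|^{(j-1)/2}$, with $c_j$ constant. Letting $t\to-\infty$ in \eqref{growth} gives $c_j=0$ for $j\geq3$. Hence
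\[\hat w=c_0|t|^{-1/2}H_0+c_1H_1+c_2|t|^{1/2}H_2.\]
If $\tau=0$, then letting $t\to0$ in \eqref{growth} gives $c_0=c_1=c_2=0$. If $\tau<0$, then \eqref{contact} shows that the quadratic polynomial $\hat w(\cdot,\tau)$ vanishes at $\xi=0$ together with its first two derivatives. Again $c_0=c_1=c_2=0$. This contradicts $\hat w\not\equiv0$.

So for large $k$ the two normalised flows coincide for $t\leq-1$. By uniqueness of compact solutions, they coincide as long as both are defined.
\end{proof}

\section{Existence and conclusion}\label{existence section}

It remains to construct an oval. We use approximation by long convex bodies, as in \cite{Whi03,HH,LZ}.

\begin{proposition}\label{existence}
There is an $O(n)\times O(1)$-invariant oval.
\end{proposition}
\begin{proof}
For $L>2$, evolve the ellipsoid $E_L=\{r^2+z^2/L^2=1\}$ from time $0$. By (D) it shrinks to a round point at a time $T_L$. Initially $q\leq1$, and $q=1$ at the tips at all times. By \eqref{q equation}, $q_t\leq0$ at any spatial maximum where $q>1$. So $q\leq1$ is preserved, and the flows are uniformly two-convex with a constant independent of $L$.

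The normal line at a point meets the axis at $z-rp$, and this is nondecreasing in $z$ by \eqref{normal line}. The squared distance from a fixed point $\bar z$ of the axis to the profile has $z$-derivative $2(z-rp-\bar z)$. So each point of $M_t$ is nearest to the point where its normal line meets the axis. It is therefore touched by an inscribed ball of radius $1/\lambda=f(q)/G\geq b/G$, where $\lambda$ is the rotational curvature. In particular $G\geq b/R$. By \eqref{R equation},
\begin{equation}\label{R bounds}
2b(T_L-t)\leq R^2\leq2f(1)(T_L-t).
\end{equation}

Let $t_L<T_L$ be the first time at which $z_+=2R$. We claim that $T_L-t_L\to0$ as $L\to\infty$. By comparison and \eqref{R bounds}, $T_L$ increases to a finite positive limit $T_\infty$. Fix $L'$ and $\theta<1$. For large $L$, the ellipsoid $E_L$ encloses the translate of $\theta E_{L'}$ by $\frac12(1-\theta^2)^{1/2}L$ along the axis. So if $L$ is large, then $z_+>2\geq2R$ for all $t<\theta^2T_{L'}$. Thus $\liminf t_L\geq\theta^2T_{L'}$. Letting $\theta\to1$ and $L'\to\infty$ proves the claim.

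Translate time and rescale so that $t_L$ becomes $-1$ and $T_L$ becomes $0$. The initial times tend to $-\infty$. By \eqref{R bounds}, at time $-1$ the hypersurfaces enclose a fixed ball and lie in another fixed ball. For $t\leq-1$, (A) bounds the curvature locally, and $G\geq c|t|^{-1/2}$. As in the proof of (B), the estimates of Krylov and Schauder yield a smooth subsequential limit on $(-\infty,-1]$.

The limit is convex, uniformly two-convex, noncollapsing and $O(n)\times O(1)$-invariant. At time $-1$ it is compact, with $z_+=2R$. So it is compact at all times by (C), and it is not a sphere.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{oval}]
Existence and symmetry follow from Proposition~\ref{existence}. Uniqueness follows from Propositions~\ref{symmetry} and~\ref{uniqueness}. By \eqref{R equation} and Lemma~\ref{rate},
\[R^2=2b|t|+(2b+o(1))\frac{|t|}{\log|t|}.\]
Integrating $(r^2)_z=-2rp$ from the equator and using Lemma~\ref{blow-up} gives $r^2=R^2-\eta z^2+o(\eta|t|)$ for $|z|\leq L|t|^{1/2}$. Together with Lemma~\ref{rate}, this yields \eqref{expansion}.
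\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
The flow is noncollapsing, by hypothesis if $n=2$ and by Theorem~\ref{noncollapsing} if $n\geq3$. If it is noncompact, then it is a shrinking cylinder or a bowl by (C). If it is compact, then it is a shrinking sphere or an oval, and the oval is unique by Theorem~\ref{oval}.
\end{proof}

\begin{thebibliography}{ADS20}

\bibitem[And94]{And94} B. Andrews, \emph{Contraction of convex hypersurfaces in Euclidean space}, Calc. Var. Partial Differential Equations 2 (1994).

\bibitem[And07]{And07} B. Andrews, \emph{Pinching estimates and motion of hypersurfaces by curvature functions}, J. Reine Angew. Math. 608 (2007).

\bibitem[ADS19]{ADS19} S. Angenent, P. Daskalopoulos and N. Sesum, \emph{Unique asymptotics of ancient convex mean curvature flow solutions}, J. Differential Geom. 111 (2019).

\bibitem[ADS20]{ADS20} S. Angenent, P. Daskalopoulos and N. Sesum, \emph{Uniqueness of two-convex closed ancient solutions to the mean curvature flow}, Ann. of Math. 192 (2020).

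\bibitem[BL25a]{BLa} R. Bamler and Y. Lai, \emph{The PDE-ODI principle and cylindrical mean curvature flows}, arXiv:2512.25050.

\bibitem[BL25b]{BLb} R. Bamler and Y. Lai, \emph{Classification of ancient cylindrical mean curvature flows and the Mean Convex Neighborhood Conjecture}, arXiv:2512.24524.

\bibitem[BLL21]{BLL} T. Bourni, M. Langford and S. Lynch, \emph{Collapsing and noncollapsing in convex ancient mean curvature flow}, arXiv:2106.06339.

\bibitem[BC19]{BC19} S. Brendle and K. Choi, \emph{Uniqueness of convex ancient solutions to mean curvature flow in $\R^3$}, Invent. Math. 217 (2019).

\bibitem[BC21]{BC21} S. Brendle and K. Choi, \emph{Uniqueness of convex ancient solutions to mean curvature flow in higher dimensions}, Geom. Topol. 25 (2021).

\bibitem[BH17]{BH} S. Brendle and G. Huisken, \emph{A fully nonlinear flow for two-convex hypersurfaces in Riemannian manifolds}, Invent. Math. 210 (2017).

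\bibitem[BN21]{BN} S. Brendle and K. Naff, \emph{A local noncollapsing estimate for mean curvature flow}, arXiv:2103.15641.

\bibitem[CDZ26]{CDZ} B. Choi, W. Du and Z. Zhao, \emph{Classification of ancient ovals in higher dimensional mean curvature flow}, arXiv:2601.09441.

\bibitem[CH26]{CH} K. Choi and R. Haslhofer, \emph{Ancient cylindrical flows with fast or slow convergence}, arXiv:2608.30787.

\bibitem[CLV23]{CLV} A. Cogo, S. Lynch and O. Vi\v{c}\'{a}nek Mart\'{i}nez, \emph{Rotational symmetry of ancient solutions to fully nonlinear curvature flows}, arXiv:2310.08301.

\bibitem[DH21]{DH} W. Du and R. Haslhofer, \emph{On uniqueness and nonuniqueness of ancient ovals}, arXiv:2105.13830.

\bibitem[HH13]{HH} R. Haslhofer and O. Hershkovits, \emph{Ancient solutions of the mean curvature flow}, arXiv:1308.4095.

\bibitem[KS80]{KS} N. V. Krylov and M. V. Safonov, \emph{A certain property of solutions of parabolic equations with measurable coefficients}, Izv. Akad. Nauk SSSR Ser. Mat. 44 (1980).

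\bibitem[LL20]{LL} M. Langford and S. Lynch, \emph{Sharp one-sided curvature estimates for fully nonlinear curvature flows and applications to ancient solutions}, J. Reine Angew. Math. 765 (2020).

\bibitem[LZ18]{LZ} P. Lu and J. Zhou, \emph{Ancient solutions for Andrews' hypersurface flow}, arXiv:1812.04926.

\bibitem[Lyn21]{Lyn} S. Lynch, \emph{Uniqueness of convex ancient solutions to hypersurface flows}, arXiv:2103.02314.

\bibitem[RL23]{RL} S. Rengaswami and M. Langford, \emph{Ancient pancake solutions to fully nonlinear curvature flows}, arXiv:2303.09078.

\bibitem[RS22]{RS} S. Risa and C. Sinestrari, \emph{Non-homothetic convex ancient solutions for flows by high powers of curvature}, arXiv:2203.05259.

\bibitem[SZ26]{SZ} W. Sheng and Y. Zhu, \emph{Past swept domains and interior noncollapsing of convex ancient flows with an elliptic homogeneous speed}, arXiv:2612.05324.

\bibitem[Whi03]{Whi03} B. White, \emph{The nature of singularities in mean curvature flow of mean-convex sets}, J. Amer. Math. Soc. 16 (2003).

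\end{thebibliography}

\end{document}
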